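\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\G{\mathcal{G}}
\def\E{\mathbb{E}}
\def\R{\mathcal{R}}
\def\N{\mathcal{N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ehom}{ehom}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\mono}{mono}

\title{Inapproximability of Spin Systems on\\ Bounded-Degree Graphs is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask which spin systems have a partition function that can be approximated efficiently on graphs of maximum degree $\Delta$. For the hard-core model the answer is known: the problem passes from tractable to NP-hard at the uniqueness threshold of the $\Delta$-regular tree. Much later work has looked for a criterion of this kind for systems with more spins. We prove that no effective criterion exists, unless P$=$NP.

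For every $\Delta\geq3$ we give an algorithm that turns a Turing machine $M$ into a connected graph $H$. If $M$ runs forever, the number of $H$-colorings has a deterministic FPTAS on all graphs of maximum degree $\Delta$. If $M$ halts, this number is NP-hard to approximate within an exponential factor, even for maximum degree $3$. The same holds for strictly positive interaction matrices, simultaneously throughout a neighborhood of computable radius. The proof shows that every local graph parameter is, up to scaling and a small error, the difference of two high-temperature free energies. We apply this to the undecidability theorem with which Bowen, Chapman, Lubotzky and Vidick refuted the Aldous--Lyons conjecture.
\end{abstract}

\section{Introduction}

A spin system is specified by a finite set $\Omega$ of spins and a symmetric nonnegative matrix $B$ indexed by $\Omega$. Its partition function on a graph $G=(V,E)$ is
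\[
Z_G(B):=\sum_{\sigma:V\to\Omega}\ \prod_{uv\in E}B(\sigma_u,\sigma_v).
\]
When $B$ is the adjacency matrix of a graph $H$, this is the number of homomorphisms from $G$ to $H$, also called $H$-colorings. Independent sets and proper colorings are special cases. Weighting each independent set $I$ by $\lambda^{|I|}$ gives the hard-core model.

Exact computation is well understood. Dyer and Greenhill \cite{DG} gave an easily checked condition on $H$ under which counting $H$-colorings is in polynomial time. They showed that otherwise it is \#P-complete, already for some bound on the degree. Approximation on graphs of unrestricted degree is rarely easier: Galanis, Goldberg and Jerrum \cite{GGJ1} proved that it is \#BIS-hard for every $H$ without trivial components. On graphs of bounded degree, however, all sufficiently weak interactions admit an FPTAS (fully polynomial-time approximation scheme). The central question is where tractability ends.

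For the hard-core model on graphs of maximum degree $\Delta$, Weitz \cite{Weitz} gave an FPTAS below the tree uniqueness threshold $\lambda_c=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$. Sly \cite{Sly10}, building on \cite{DFJ,MWW}, proved hardness just above $\lambda_c$. Galanis, Ge, \v{S}tefankovi\v{c}, Vigoda and Yang \cite{GGSVY} extended this to all $\lambda>\lambda_c$ for $\Delta\neq4,5$. The remaining degrees were settled in \cite{SS,GSV16}, and the critical point itself has a randomized approximation scheme (FPRAS) \cite{CCYZ}. The uniqueness threshold governs all antiferromagnetic two-spin systems in the same way \cite{SST,LLY,SS}.

With more spins the picture is incomplete. Galanis, \v{S}tefankovi\v{c} and Vigoda \cite{GSV15} gave a general sufficient condition for hardness in terms of dominant phases. For the antiferromagnetic Potts model with an even number of colors, it applies up to what is now known to be the tree uniqueness threshold \cite{WXY}. On the other hand, the tree is not always the worst case for uniqueness \cite{Sly08}, and the known hardness threshold for the ferromagnetic Potts model is not its uniqueness threshold \cite{GSVY}. These examples leave room for a more refined criterion. Such a criterion does exist when each vertex comes with a list of allowed spins: there is then an explicit trichotomy, valid for $\Delta\geq6$ \cite{GGJ2}.

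We show that for general spin systems there is no effective criterion. Let $\G_\Delta$ be the class of finite simple graphs of maximum degree at most $\Delta$, and write $|G|$ for the number of vertices of $G$. Call a spin system \emph{hard} if, for some $c>0$, it is NP-hard to approximate its partition function within a factor $e^{c|G|}$ for $G\in\G_3$. Hardness is under deterministic polynomial-time Turing reductions.

\begin{theorem}\label{thm:main}
For every $\Delta\geq3$ there is an algorithm which, given a Turing machine $M$, outputs a connected simple graph $H$ such that:
\begin{itemize}
\item if $M$ does not halt, then counting $H$-colorings has an FPTAS on $\G_\Delta$;
\item if $M$ halts, then counting $H$-colorings is hard.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:re}
Fix $\Delta\geq3$. Unless P$=$NP, the set of graphs $H$ for which counting $H$-colorings has an FPTAS on $\G_\Delta$ is not recursively enumerable. The same holds for an FPRAS, unless NP$=$RP.
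\end{corollary}

Thus every sufficient condition for tractability that can be certified by a finite computation misses some tractable system. So does every sound, recursively axiomatized proof system.

Theorem~\ref{thm:main} is not an effect of hard constraints, or of tuning a system exactly to a critical point. It persists for positive matrices that are known only approximately.

\begin{theorem}\label{thm:open}
For every $\Delta\geq3$ there is an algorithm which, given a Turing machine $M$, outputs a symmetric matrix $B$ with positive rational entries and a rational $\xi\in(0,1)$ with the following property. Let $B'$ be any symmetric matrix with $|B'(s,t)/B(s,t)-1|\leq\xi$ for all $s,t$.
\begin{itemize}
\item If $M$ does not halt, then $Z_G(B')\neq0$ for all $G\in\G_\Delta$, even for complex $B'$. If $B'$ is rational, then $Z_G(B')$ has an FPTAS on $\G_\Delta$.
\item If $M$ halts and $B'$ is rational, then $B'$ is hard.
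\end{itemize}
\end{theorem}

The number of spins in these theorems grows with $M$. They say nothing about any particular small system, such as proper colorings, and they do not decide the complexity of \#BIS, for which a subexponential algorithm was found recently \cite{LY}.

The closest earlier results we know are the undecidability of the spectral gap and of phase diagrams for quantum lattice Hamiltonians \cite{CPW,BCW}, and Cs\'oka's undecidability theorem for limits of bounded-degree graphs \cite{Csoka}. None of them concerns the complexity of counting. Our setting has a different difficulty: the approximation scheme must work on \emph{every} graph in $\G_\Delta$, and these graphs carry no labels or lattice structure. Our source of undecidability is the work of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}, which builds on MIP$^*=$RE \cite{JNVWY}.

Section~\ref{sec:overview} describes the construction, states five lemmas, and derives the main results from them. Section~\ref{sec:cluster} sets up the cluster expansion. Sections~\ref{sec:difference} and~\ref{sec:conclude} prove the three principal lemmas, and Section~\ref{sec:remaining} proves the other two.

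\section{Overview}\label{sec:overview}

Our spin system has two kinds of spins, \emph{active} and \emph{passive}, and edges joining the two kinds are heavily penalized. We arrange that the free energy of the active phase, minus that of the passive phase, follows a graph parameter determined by $M$. If $M$ does not halt, then on every finite graph the active phase loses by an amount proportional to the volume. Active regions are then rare defects, and an expansion around the passive phase converges. If $M$ halts, the active phase wins on some finite graph. Copies of this graph force an instance of \textsc{Max-Cut} into the active phase, which contains a low-temperature antiferromagnet.

Fix $\Delta\geq3$ throughout. For $U\subseteq V$, let $E(U)$ be the set of edges inside $U$, and let $\partial U$ be the set of edges with exactly one endpoint in $U$. We identify $U$ with the induced subgraph $G[U]$ in expressions such as $Z_U(B)$.

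\subsection{The Aldous--Lyons Problem Revisited}

A \emph{test} consists of integers $k,r\geq1$ and a function $p$ with rational values in $[0,1]$. The function is defined on sets of words of length at most $r$ in $k$ letters and their inverses. Given permutations $\pi=(\pi_1,\dots,\pi_k)$ of a finite nonempty set $X$, let
\[
\mathrm{val}(\pi):=\frac1{|X|}\sum_{x\in X}p\big(\{w: w(\pi)x=x\}\big).
\]
In the language of \cite{BCLV}, $p$ is the acceptance probability of a subgroup test and $\pi$ is a finitely described strategy. The following is the result behind the refutation of the conjecture of Aldous and Lyons \cite{AL}.

\begin{theorem}[Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}]\label{thm:bclv}
There is an algorithm which, given a Turing machine $M$, outputs a test and a rational $\eta\in(0,1]$ with the following properties. If $M$ halts, then $\mathrm{val}(\pi)=1$ for some $\pi$. If $M$ does not halt, then $\mathrm{val}(\pi)\leq1-\eta$ for all $\pi$.
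\end{theorem}

The gap $\eta$ is what makes our expansion converge. The usual encodings of computation by tilings do not provide such a gap, since large patches of an unending computation have negligible boundary.

A \emph{local parameter} is a function on $\G_\Delta$ of the form
\[
\Psi(G)=\sum_{v\in V}\psi\big(\mathrm{Ball}_R(G,v)\big).
\]
Here $\mathrm{Ball}_R(G,v)$ is the isomorphism type of the rooted subgraph induced by the vertices within distance $R$ of $v$, and $\psi$ is a finite table of rationals. Call a graph \emph{admissible} if it is connected and bipartite, lies in $\G_3$, and has a vertex of degree at most $2$.

\begin{lemma}\label{lem:encode}
From $M$ one can compute a local parameter $\Psi$ with the following properties. If $M$ does not halt, then $\Psi(G)\leq-|G|$ for all $G\in\G_\Delta$. If $M$ halts, then $\Psi(G)\geq|G|$ for arbitrarily large admissible graphs $G$.
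\end{lemma}

\subsection{Differences of Free Energies}

We use the following constants, which depend only on $\Delta$:
\begin{equation}\label{eq:constants}
\eps_0:=\frac1{3\Delta^22^{\Delta+1}},\qquad
\Lambda:=\frac{16\Delta^2}{\eps_0},\qquad
\theta:=\frac1{2\Delta^2\Lambda},\qquad
\delta:=\Big(\frac{\theta\eps_0}{2^{\Delta+2}}\Big)^2.
\end{equation}
A symmetric rational matrix is \emph{weak} if all its entries are within $\delta$ of $1$. Recall that $Z_G(W\otimes W')=Z_G(W)Z_G(W')$. A tensor product of weak matrices may therefore have very large entries, although it is only a stack of independent high-temperature systems.

A single free energy cannot imitate an arbitrary local parameter. For instance, among triangle-free $\Delta$-regular graphs, $Z_G(B)^{1/|G|}$ is maximized by $K_{\Delta,\Delta}$ whatever $B$ is \cite{SSSZ}. The next lemma shows that a difference of two free energies can.

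\begin{lemma}\label{lem:difference}
Given a local parameter $\Psi$, one can compute an integer $L\geq2\Lambda$ and two tensor products $P,Q$ of weak matrices such that $h(G):=\ln Z_G(P)-\ln Z_G(Q)$ satisfies
\[
|h(G)-L\Psi(G)|\leq L|G|/2\qquad\text{for all }G\in\G_\Delta.
\]
\end{lemma}

\subsection{The Spin System}\label{sec:system}

Let $P,Q$ be as in Lemma~\ref{lem:difference}, with spin sets $\Omega_P,\Omega_Q$. The active spins are the pairs in $\{+,-\}\times\Omega_P$, and the passive spins are the elements of $\Omega_Q$. Let $\Omega$ be the disjoint union of these two sets. Define
\[
B(s,t):=\begin{cases}
Q(s,t)&\text{if $s,t$ are passive},\\
P(x,y)&\text{if $s=(a,x)$, $t=(b,y)$ and $a\neq b$},\\
e^{-\beta}P(x,y)&\text{if $s=(a,x)$, $t=(a,y)$},\\
e^{-J}&\text{if exactly one of $s,t$ is active}.
\end{cases}
\]

We now choose the parameters. \textsc{Max-Cut} is APX-hard on $\G_3$ \cite{AK}. Hence there is an absolute rational constant $\gamma\in(0,1)$ such that it is NP-hard to estimate the maximum cut of an $n$-vertex graph in $\G_3$ within $\gamma n$. Let $\ell$ be the number of weak factors of $Q$. Let $C\geq1$ be an integer such that $|\Omega|\leq e^C$ and all entries of $P$ and $Q$ lie in $[e^{-C},e^C]$. Put
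\[
C_1:=\ell+C/\theta,\qquad C_2:=\Lambda^2e^{2(\Delta+1)(C+2C_1)},\qquad d:=\lceil4/\gamma\rceil.
\]
Choose $\beta$ and $J$ to be logarithms of integers, and $\xi>0$ to be rational, so that
\begin{equation}\label{eq:parameters}
\beta\geq\frac{24(C+1)}\gamma,\qquad
J\geq2C_1+3^{6d+5}\beta,\qquad
\xi\leq\min\Big\{\delta,\frac1{3\Delta C_2}\Big\}.
\end{equation}
All these choices are effective, and $B$ has positive rational entries.

One notion of perturbation will cover both of our theorems. Let $B'$ be a complex symmetric matrix indexed by $\Omega\times[N]$, and write
\[
B'\big((s,i),(t,j)\big)=B(s,t)\big(1+\zeta_{st}(i,j)\big).
\]
For the edge set $F$ of a graph in $\G_\Delta$ and an assignment $\sigma$ of spins from $\Omega$ to its vertices, put
\[
\zeta_\sigma(F):=\E\prod_{uv\in F}\zeta_{\sigma_u\sigma_v}(i_u,i_v),
\]
where the $i_v$ are independent and uniform in $[N]$. We call $B'$ a \emph{refinement} of $B$ if $|\zeta_\sigma(F)|\leq\xi^{|F|}$ for all $F$ and $\sigma$. Expanding the product over edges gives
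\begin{equation}\label{eq:refine}
\bar Z_G:=N^{-|G|}Z_G(B')=\sum_{\sigma:V\to\Omega}\R_\sigma(V)\prod_{uv\in E}B(\sigma_u,\sigma_v),
\qquad
\R_\sigma(U):=\sum_{F\subseteq E(U)}\zeta_\sigma(F).
\end{equation}

\begin{lemma}\label{lem:easy}
Suppose that $h(G)\leq-\Lambda|G|$ for all $G\in\G_\Delta$, and let $B'$ be a refinement of $B$. Then $Z_G(B')\neq0$ for all $G\in\G_\Delta$. If $B'$ is nonnegative and rational, then $Z_G(B')$ has an FPTAS on $\G_\Delta$.
\end{lemma}

\begin{lemma}\label{lem:hard}
Suppose that $h(G)\geq\Lambda|G|$ for arbitrarily large admissible graphs $G$. Then every nonnegative rational refinement of $B$ is hard.
\end{lemma}

\begin{lemma}\label{lem:zeroone}
From $B$ and $\xi$ one can compute a connected simple graph $H$ and a rational $b>0$ such that $b$ times the adjacency matrix of $H$ is a refinement of $B$.
\end{lemma}

\subsection{Proofs of Main Theorems}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:open}]
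Given $M$, compute $\Psi$ by Lemma~\ref{lem:encode} and then $L,P,Q$ by Lemma~\ref{lem:difference}. Construct $B$ and $\xi$ as in Section~\ref{sec:system}.

If $M$ does not halt, then $h(G)\leq-L|G|/2\leq-\Lambda|G|$ on $\G_\Delta$, so Lemma~\ref{lem:easy} applies. If $M$ halts, then $h(G)\geq L|G|/2\geq\Lambda|G|$ on arbitrarily large admissible graphs, so Lemma~\ref{lem:hard} applies.

Every matrix $B'$ in Theorem~\ref{thm:open} is a refinement with $N=1$, which proves that theorem. For Theorem~\ref{thm:main}, take the refinement from Lemma~\ref{lem:zeroone}. Its partition function is $b^{|E|}$ times the number of $H$-colorings of $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:re}]
A hard system has no FPTAS unless P$=$NP. It has no FPRAS unless NP$\,\subseteq\,$BPP, which is equivalent to NP$=$RP. Under the respective assumption, the graph $H$ of Theorem~\ref{thm:main} thus belongs to the set in question exactly when $M$ does not halt. The set of non-halting machines is not recursively enumerable.
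\end{proof}

\subsection{On the Use of Earlier Results}

We use two results without proof: Theorem~\ref{thm:bclv} and the APX-hardness of \textsc{Max-Cut} on $\G_3$. Several of our techniques are also borrowed. The induction in Section~\ref{sec:cluster} is Dobrushin's \cite{Dob}. Algorithms that truncate such expansions go back to \cite{Bar,PR,HPR}, and the treatment of defects in Section~\ref{sec:easy} is in the style of Pirogov--Sinai theory. Expansions of additive parameters over connected induced subgraphs appear in \cite{CF,PR}. Lemma~\ref{lem:difference} is a relative of the independence of subgraph densities proved by Erd\H{o}s, Lov\'asz and Spencer \cite{ELS}. Reductions that lock a gadget into a phase originate in \cite{DFJ,Sly10}.

\section{Cluster Expansion Revisited}\label{sec:cluster}

Fix $G\in\G_\Delta$. In sums over $X$, the letter $X$ will denote a nonempty connected set of vertices. At most $\Delta^{2k}$ such sets of size $k$ contain a given vertex, since each is the range of a walk of length $2(k-1)$ from that vertex. By \eqref{eq:constants}, for every $v$,
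\begin{equation}\label{eq:sum}
\sum_{X\ni v}(\theta\Lambda)^{|X|}\leq\sum_{k\geq1}2^{-k}=1.
\end{equation}

A function $\Xi$ on subsets of $V$ is \emph{multiplicative} if $\Xi(\emptyset)=1$ and $\Xi(U\cup U')=\Xi(U)\Xi(U')$ whenever $U,U'$ are disjoint and not joined by an edge. Its \emph{M\"obius transform} is
\[
w(Y):=\sum_{U\subseteq Y}(-1)^{|Y\setminus U|}\,\Xi(U),\qquad\text{so that}\qquad\Xi(U)=\sum_{Y\subseteq U}w(Y).
\]
The function $\Xi$ is multiplicative if and only if $w$ is.

\begin{lemma}\label{lem:cluster}
Let $\Xi$ be a complex multiplicative function whose M\"obius transform satisfies $|w(Y)|\leq\eps^{|Y|}$ for all $Y$, where $0<\eps\leq\eps_0$. Then $\Xi$ never vanishes, and
\[
\big|\Xi(U)/\Xi(U\setminus\{v\})-1\big|\leq1/2\qquad\text{for all }v\in U.
\]
Define $\ln\Xi(U)$ by adding the principal logarithms of these ratios as the vertices are removed in a fixed order. Then $|\ln\Xi(U)|\leq|U|$. The M\"obius transform $\phi$ of $\ln\Xi$ is supported on nonempty connected sets, and
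\[
|\phi(X)|\leq(4\eps/\eps_0)^{|X|}.
\]
\end{lemma}

\begin{proof}
For complex $t$ with $|t|\leq\eps_0/\eps$, put $\Xi_t(U):=\sum_{Y\subseteq U}t^{|Y|}w(Y)$. We prove the bound on ratios for $\Xi_t$ by induction on $|U|$. Let $X^+$ consist of $X$ and its neighbors. Splitting according to the component of $Y$ that contains $v$,
\[
\Xi_t(U)=\Xi_t(U\setminus\{v\})+\sum_{v\in X\subseteq U}t^{|X|}w(X)\,\Xi_t(U\setminus X^+).
\]
By induction, $|\Xi_t(U\setminus X^+)|\leq2^{(\Delta+1)|X|}|\Xi_t(U\setminus\{v\})|$. The ratio therefore differs from $1$ by at most $\sum_{k\geq1}(\Delta^22^{\Delta+1}\eps_0)^k=1/2$.

It follows that $\ln\Xi_t(U)$ is analytic in $t$, vanishes at $t=0$, and has modulus at most $|U|$. By continuity in $t$ it is additive over the components of $U$. Hence its M\"obius transform $\phi_t$ vanishes on disconnected sets, and also on the empty set. Moreover $|\phi_t(X)|\leq2^{|X|}|X|\leq4^{|X|}$.

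Now give each vertex its own variable $t_v$. As a power series, $\ln\Xi_t(U)$ is obtained from $\ln\Xi_t(X)$ by setting $t_v=0$ for $v\notin U$. The alternating sum defining $\phi_t(X)$ thus keeps only the monomials that involve every vertex of $X$. So $\phi_t(X)$ vanishes to order at least $|X|$ at $t=0$, and the Schwarz lemma gives the bound at $t=1$.
\end{proof}

If $\Xi$ is real, the lemma shows that it is positive and that $\ln\Xi$ is the usual logarithm.

\begin{corollary}\label{cor:weak}
Consider a collection of factors, each supported on a vertex or an edge of $G$, with every vertex in at most $\Delta$ supports. Let $\zeta$ be a complex function on subcollections with $\zeta(\emptyset)=1$ and $|\zeta(F)|\leq\delta^{|F|}$. Suppose that $\zeta(F\cup F')=\zeta(F)\zeta(F')$ whenever $F$ and $F'$ cover disjoint sets of vertices. Let $\Xi(U)$ be the sum of $\zeta(F)$ over all $F$ supported inside $U$. Then the conclusions of Lemma~\ref{lem:cluster} hold, with $|\phi(X)|\leq\theta^{|X|}$.
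\end{corollary}

\begin{proof}
Here $w(Y)$ is the sum of $\zeta(F)$ over those $F$ that cover exactly $Y$, and it is multiplicative. There are at most $2^{\Delta|Y|}$ such $F$, each of size at least $|Y|/2$. So we may take $\eps=2^\Delta\sqrt\delta=\theta\eps_0/4$.
\end{proof}

In particular, suppose that the entries of a complex symmetric matrix $W$ are within $\delta$ of $1$. The corollary applies to $\E\prod_{uv\in E(U)}W(\sigma_u,\sigma_v)$, where the spins are independent and uniform: take $\zeta(F)=\E\prod_{uv\in F}(W(\sigma_u,\sigma_v)-1)$. It also applies when some vertices outside $U$ have fixed spins. Each edge to such a vertex becomes a factor supported on a single vertex.

\section{Analysis of the Free Energy Difference}\label{sec:difference}

This section proves Lemma~\ref{lem:difference}. For a simple graph $F$, let $\ehom(F,G)$ count the homomorphisms from $F$ to $G$ that send distinct edges to distinct edges. We first write $\Psi$ in terms of these counts. We then extract each count from the free energies of weak matrices.

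\subsection{Reducing to Subgraph Counts}

\begin{lemma}\label{lem:linear}
Given a local parameter $\Psi$, one can compute a rational $a_0$ and finitely many rationals $a_F$, indexed by connected simple graphs with at least one edge, such that
\[
\Psi(G)=a_0|G|+\sum_Fa_F\ehom(F,G)\qquad\text{for all }G\in\G_\Delta.
\]
\end{lemma}

\begin{proof}
The M\"obius transform of $U\mapsto\Psi(G[U])$ at a set $Y$ depends only on the isomorphism type of $G[Y]$. It equals
\[
\sum_{v\in Y}\ \sum_{v\in U\subseteq Y}(-1)^{|Y\setminus U|}\,\psi\big(\mathrm{Ball}_R(G[U],v)\big).
\]
Suppose that some $y\in Y$ is at distance more than $R$ from $v$ in $G[Y]$. Then adding or removing $y$ does not change the ball, and the inner sum vanishes. So only connected sets with at most $\Delta^{R+1}$ vertices contribute. Hence $\Psi$ is a computable linear combination of the numbers of induced copies of finitely many connected graphs.

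Let $\inj(F,G)$ count injective homomorphisms. By inclusion--exclusion over non-edges, the number of induced copies of a connected graph is a rational combination of counts $\inj(F,G)$ with $F$ connected. Finally,
\[
\ehom(F,G)=\inj(F,G)+\sum_{F'}\inj(F',G),
\]
with one term $F'$ for each nontrivial partition of $V(F)$ whose quotient has no loops or parallel edges. Each $F'$ is connected and has fewer vertices than $F$. By induction, every $\inj(F,\cdot)$ is a combination of the functions $\ehom(F',\cdot)$ with $F'$ connected. The one-vertex graph contributes the term $a_0|G|$.
\end{proof}

\subsection{Isolating One Subgraph}

Let $F$ be connected with $m\geq1$ edges. A \emph{half-edge} is a pair $(a,e)$, where $a$ is an endpoint of the edge $e$ of $F$. The \emph{star} of $a$ is the set of half-edges at $a$. Let $\Omega_F$ be the set of vectors $x$ of signs, indexed by half-edges, whose product over each star is $1$. For uniform $x\in\Omega_F$, the product of $x$ over a set of half-edges has expectation $1$ if the set is a union of stars, and expectation $0$ otherwise.

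For $z=(z_e)_{e\in E(F)}$ define the symmetric matrix
\[
W_z(x,y):=1+\sum_{e=ab\in E(F)}z_e\big(x_{a,e}\,y_{b,e}+x_{b,e}\,y_{a,e}\big),\qquad x,y\in\Omega_F.
\]
Put $\rho:=\delta/(2m)$. The entries of $W_z$ are within $\delta$ of $1$ when all $|z_e|\leq\rho$.

\begin{lemma}\label{lem:isolate}
For $0<t\leq\rho/2$ and $G\in\G_\Delta$,
\[
\bigg|(2t)^{-m}\sum_{s\in\{\pm1\}^{E(F)}}\Big(\prod_es_e\Big)\ln Z_G(W_{ts})-\ehom(F,G)\bigg|\leq\frac{2t}{\rho^{m+1}}\,|G|.
\]
\end{lemma}

\begin{proof}
Let $A(z):=|\Omega_F|^{-|G|}Z_G(W_z)$. Expand the product over the edges of $G$, and consider the nonconstant monomials in which no $z_e$ is repeated. Such a term places a nonempty set of edges of $F$ on distinct edges of $G$, each with one of two orientations. Its expectation is $1$ if the half-edges placed at every vertex of $G$ form a union of stars, and is $0$ otherwise.

Since $F$ is connected, the first case forces all edges of $F$ to be placed, with each star at a single vertex. These placements are exactly the maps counted by $\ehom(F,G)$. Thus, modulo the ideal generated by the squares $z_e^2$,
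\[
A(z)\equiv1+\ehom(F,G)\prod_ez_e,\qquad\ln A(z)\equiv\ehom(F,G)\prod_ez_e.
\]

By Corollary~\ref{cor:weak}, $\ln A(z)$ is analytic and bounded by $|G|$ on the polydisc $|z_e|\leq\rho$. So the function
\[
f(t):=2^{-m}\sum_s\Big(\prod_es_e\Big)\ln A(ts)
\]
is analytic and bounded by $|G|$ for $|t|\leq\rho$. The signed average keeps only the monomials that are odd in every variable. Hence $f(t)=\ehom(F,G)\,t^m+O(t^{m+1})$. For $0<t\leq\rho/2$, Cauchy's estimates bound the remainder by $2|G|(t/\rho)^{m+1}$. The normalization of $A$ cancels in $f$, because the signs $\prod_es_e$ sum to zero.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:difference}}

Expand $\Psi$ by Lemma~\ref{lem:linear}. For each $F$ that occurs, let $m_F$ and $\rho_F$ be as above. Choose rationals $0<t_F\leq\rho_F/2$ so small that
\[
\sum_F\frac{2t_F|a_F|}{\rho_F^{m_F+1}}\leq\frac14.
\]
Choose an integer $L\geq2\Lambda$ such that every $k_F:=La_F(2t_F)^{-m_F}$ is an integer.

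For each $F$ and each sign vector $s$, take $|k_F|$ copies of the weak matrix $W_{t_Fs}$. Put them into $P$ if $k_F\prod_es_e>0$, and into $Q$ otherwise. By Lemma~\ref{lem:isolate}, their total contribution to $h(G)$ is within $L|G|/4$ of $L\sum_Fa_F\ehom(F,G)$.

Finally, choose an integer $j$ with $|j\ln2-La_0|\leq1$. Put the all-ones matrix of order $2^{|j|}$ into $P$ if $j\geq0$, and into $Q$ otherwise. It contributes $j|G|\ln2$. The total error is at most $L|G|/4+|G|\leq L|G|/2$. \qed

\section{Concluding the Proofs of Lemmata~\ref{lem:easy} and~\ref{lem:hard}}\label{sec:conclude}

\subsection{Proof of Lemma~\ref{lem:easy}}\label{sec:easy}

The two phases differ by much less than the free energy of either one, so a direct expansion of $Z_G(B')$ would lose the cancellation between them. We first divide by the partition function of the passive phase. For $U\subseteq V$ let
\[
\Xi(U):=\frac1{Z_U(Q)}\sum_{\sigma:U\to\Omega}e^{-J\,b_U(\sigma)}\,\R_\sigma(U)\prod_{uv\in E(U)}B(\sigma_u,\sigma_v),
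\]
where $b_U(\sigma)$ counts the edges from active vertices of $U$ to $V\setminus U$. This function is multiplicative, and $\Xi(V)=\bar Z_G/Z_G(Q)$ by \eqref{eq:refine}. We will show that its M\"obius transform satisfies
\begin{equation}\label{eq:goal}
|w(Y)|\leq(2/\Lambda)^{|Y|}\qquad\text{for all }Y\subseteq V.
\end{equation}

\paragraph{Defects.}
A \emph{defect} is a triple $(S,F,\tau)$ with $S\subseteq V$ and $F\subseteq E$. Write $K$ for the set of endpoints of $F$ outside $S$, and put $D:=S\cup K$. The map $\tau:D\to\Omega$ is active on $S$ and passive on $K$. The weight of the defect is
\[
a(S,F,\tau):=e^{-J|\partial S|}\,\zeta_\tau(F)\prod_{uv\in E(S)\cup E(K)}B(\tau_u,\tau_v).
\]
For $U'\subseteq V\setminus D$, let $Z^\tau_{U'}(Q)$ be the passive partition function on $U'$, including the edges from $U'$ to $K$, where $K$ carries the spins $\tau$. Expand $\R_\sigma(U)$ and let $S$ be the set of active vertices. This gives
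\begin{equation}\label{eq:defects}
\Xi(U)=\sum_{(S,F,\tau):\,D\subseteq U}a(S,F,\tau)\,\frac{Z^\tau_{U\setminus D}(Q)}{Z_U(Q)}.
\end{equation}

Apply Corollary~\ref{cor:weak} to each of the $\ell$ weak factors of $Q$, and add $\ln|\Omega_Q|\leq C$ to the coefficient of each single vertex. We obtain
\begin{equation}\label{eq:passive}
\ln Z_U(Q)=\sum_{X\subseteq U}\phi(X),\qquad
\ln Z^\tau_{U'}(Q)=\sum_{X\subseteq U'}\phi^\tau(X),\qquad
|\phi(X)|,\,|\phi^\tau(X)|\leq C_1\theta^{|X|}.
\end{equation}
These coefficients are M\"obius transforms, so $\phi^\tau(X)=\phi(X)$ when $X$ has no neighbor in $K$. Therefore, for $U\supseteq D$,
\[
\frac{Z^\tau_{U\setminus D}(Q)}{Z_U(Q)}=\frac1{Z_S(Q)}\exp\Big(\sum_{X\subseteq U}\nu(X)\Big),
\qquad
\nu(X):=\phi^\tau(X)\mathbf 1_{X\cap D=\emptyset}-\phi(X)\mathbf 1_{X\not\subseteq S}.
\]
The function $\nu$ depends on the defect but not on $U$.

Suppose $\nu(X)\neq0$. Then $X$ contains a vertex of $K$, or a neighbor of $K$, or an edge of $\partial S$. The last case arises when the connected set $X$ meets $S$ without lying inside it. By \eqref{eq:sum},
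\begin{equation}\label{eq:nu}
\sum_X|\nu(X)|\Lambda^{|X|}\leq2C_1\big((\Delta+1)|K|+|\partial S|\big).
\end{equation}
The important point is that this bound involves the boundary of $S$ and not its volume.

\paragraph{Bounding the M\"obius transform.}
Fix a defect with $D\subseteq Y$. Expanding the exponential as a power series,
\[
\sum_{D\subseteq U\subseteq Y}(-1)^{|Y\setminus U|}\exp\Big(\sum_{X\subseteq U}\nu(X)\Big)
=\sum_{k\geq0}\frac1{k!}\sum_{\substack{X_1,\dots,X_k\\D\cup X_1\cup\dots\cup X_k=Y}}\ \prod_{i=1}^k\nu(X_i).
\]
Every term on the right has $\sum_i|X_i|\geq|Y\setminus D|$. The whole sum therefore has modulus at most
\[
\Lambda^{-|Y\setminus D|}\exp\Big(\sum_X|\nu(X)|\Lambda^{|X|}\Big).
\]
Next fix $S$ and $F$. Summing over $\tau$ and using the hypothesis on $h$,
\[
\frac{\sum_\tau|a(S,F,\tau)|}{Z_S(Q)}
\leq e^{-J|\partial S|}\,\xi^{|F|}\,e^{C(\Delta+1)|K|}\,2^{|S|}\frac{Z_S(P)}{Z_S(Q)}
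\leq e^{-J|\partial S|}\,\xi^{|F|}\,e^{C(\Delta+1)|K|}\,(2e^{-\Lambda})^{|S|}.
\]
Combine these two estimates with \eqref{eq:defects} and \eqref{eq:nu}. Since $|K|\leq2|F|$ and $J\geq2C_1$, we get
\[
\Lambda^{|Y|}|w(Y)|
\leq\sum_{S\subseteq Y}(2\Lambda e^{-\Lambda})^{|S|}\sum_{F\subseteq E(Y)}(\xi C_2)^{|F|}
\leq\Big(\frac43\Big)^{|Y|}\Big(1+\frac1{3\Delta}\Big)^{\Delta|Y|}
\leq2^{|Y|}.
\]
This proves \eqref{eq:goal}.

\paragraph{The algorithm.}
Lemma~\ref{lem:cluster} applies with $\eps=2/\Lambda=\eps_0/(8\Delta^2)$. It shows that $\Xi(V)\neq0$, and hence $Z_G(B')\neq0$. It also shows that the M\"obius transform $\chi$ of $\ln\Xi$ satisfies $|\chi(X)|\leq(2\Delta^2)^{-|X|}$.

Now let $B'$ be nonnegative and rational, and let $n=|G|$. Then
\[
\ln Z_G(B')=n\ln N+\sum_X\big(\phi(X)+\chi(X)\big).
\]
The sets with $|X|>k$ contribute at most $n(C_1+1)2^{-k}$ in absolute value. For relative error $\epsilon$ it suffices to take $k=\lceil\log_2(4n(C_1+1)/\epsilon)\rceil$.

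The connected sets of size at most $k$ can be listed in time $ne^{O(k)}$. Each coefficient $\phi(X)$ or $\chi(X)$ is an alternating sum of the logarithms of $Z_U(Q)$ or $\Xi(U)$ over $U\subseteq X$. These are positive rationals, computable by enumeration in time $e^{O(k)}$. Evaluating the logarithms to inverse-polynomial precision gives an FPTAS. \qed

\subsection{Proof of Lemma~\ref{lem:hard}}

Since $\xi\leq\delta$, Corollary~\ref{cor:weak} applies to $\R_\sigma$ for every $\sigma$. Together with \eqref{eq:sum}, it gives $\R_\sigma(U)>0$ and
\begin{equation}\label{eq:R}
\ln\R_\sigma(U)=\sum_{X\subseteq U}\chi_\sigma(X),\qquad\sum_{X\ni v}|\chi_\sigma(X)|\leq\frac12.
\end{equation}
Here $\chi_\sigma(X)$ depends only on $G[X]$ and the spins in $X$. In particular, changing $\sigma$ on a set $T$ changes $\ln\R_\sigma(V)$ by at most $|T|$.

\paragraph{The gadget.}
Put $g(G):=h(G)-\Lambda|G|/2$. This function is additive over components, and deleting an edge changes it by at most $2C$. By hypothesis, some admissible graph has $g>J/2$. Let $\Gamma$ be such a graph with the fewest vertices, and let $u$ be a vertex of $\Gamma$ of degree at most $2$.

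Let $T\subseteq V(\Gamma)$ be nonempty. Since $\Gamma$ is connected, $\Gamma-T$ has at most $|\partial T|$ components. Each of them is admissible and smaller than $\Gamma$, so it has $g\leq J/2$. Thus $J/2<g(\Gamma)\leq g(T)+(J/2+2C)|\partial T|$, that is,
\begin{equation}\label{eq:minimal}
h(T)\geq\frac\Lambda2|T|+\frac J2-\Big(\frac J2+2C\Big)|\partial T|.
\end{equation}

Let $\mu$ be the distribution on maps $\sigma:V(\Gamma)\to\Omega$ given by the terms of \eqref{eq:refine}. We claim that
\begin{equation}\label{eq:locked}
\mu(u\text{ is passive})\leq e^{-J/2}.
\end{equation}
Fix a connected set $T\ni u$. Fix also spins outside $T$ such that all neighbors of $T$ are active. We compare two ways of filling in $T$, counting only the edges that meet $T$.

The passive fillings have total weight $e^{-J|\partial T|}Z_T(Q)$. The active fillings have total weight at least $e^{-(\beta+C)|\partial T|}Z_T(P)$, as we see by taking the signs from a proper $2$-coloring of $T$. The factors $\R_\sigma$ of any two fillings differ by a factor of at most $e^{|T|}$. So the probability that $T$ is the passive component containing $u$ is at most
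\[
\exp\big(|T|-h(T)-(J-\beta-C)|\partial T|\big)\leq e^{-J/2}\,e^{-(\Lambda/2-1)|T|}.
\]
Here we used \eqref{eq:minimal} and $J/2\geq\beta+3C$. There are at most $9^k$ choices of $T$ of size $k$, and $e^{\Lambda/2-1}\geq18$. Summing over $T$ proves \eqref{eq:locked}.

For $s\in\Omega$ put $m(s):=\E_\mu B(s,\sigma_u)$. By \eqref{eq:locked} and the definition of $B$,
\begin{equation}\label{eq:message}
e^{-\beta-C-1}\leq m(s)\leq e^C\quad\text{for active }s,
\qquad\quad
m(s)\leq e^{C+1-J/2}\quad\text{for passive }s.
\end{equation}

\paragraph{The reduction.}
Let $I\in\G_3$ have $n$ vertices. Let $\mono(I)$ be the least number of monochromatic edges in a $2$-coloring of $I$, which is the number of edges minus the maximum cut. We will estimate $\mono(I)$ within $\gamma n$. Components can be treated separately, and small ones by enumeration. So assume that $I$ is connected and $n\geq d$.

Greedily choose a maximal set $\N$ of vertices at pairwise distance more than $2d$. The balls of radius $d$ around these vertices are disjoint, and each has at least $d$ vertices. Hence $|\N|\leq n/d$.

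For each $x\in\N$, replace one edge at $x$ by a path of length three, and mark the new neighbor of $x$. Call the resulting graph $I'$ and the set of marked vertices $\N'$. Then:
\begin{itemize}
\item $\mono(I')=\mono(I)$;
\item $I'$ has at most $2n$ vertices and at most $5n/2$ edges;
\item every vertex of $I'$ is within distance $6d+2$ of $\N'$.
\end{itemize}
Form $G$ by joining each vertex of $\N'$ to the vertex $u$ in its own copy of $\Gamma$. Then $G\in\G_3$ and $|G|\leq(2+|\Gamma|)n$.

Every connected set in $G$ either meets $I'$ or lies inside one gadget. By \eqref{eq:R}, the sets that meet $I'$ contribute at most $n$ in absolute value to $\ln\R_\sigma(V)$. Dropping them and summing over the spins in the gadgets gives
\begin{equation}\label{eq:factor}
\big|\ln\bar Z_G-|\N|\ln\bar Z_\Gamma-\ln\Sigma\big|\leq n,
\qquad
\Sigma:=\sum_{\sigma:V(I')\to\Omega}\ \prod_{vv'\in E(I')}B(\sigma_v,\sigma_{v'})\prod_{v\in\N'}m(\sigma_v).
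\end{equation}

For a lower bound on $\Sigma$, take a single all-active configuration whose signs form an optimal $2$-coloring. By \eqref{eq:message},
\[
\ln\Sigma\geq-\beta\mono(I)-3(C+1)n-\beta n/d.
\]

For an upper bound, consider a configuration with passive set $T$, and put $k:=|\partial T|+|T\cap\N'|$. A shortest path from a vertex of $T$ to $\N'$ either leaves $T$ or ends in $T\cap\N'$. A ball of radius $6d+2$ in $I'$ has at most $3^{6d+3}$ vertices, so $|T|\leq3^{6d+3}k$.

At least $\mono(I)-3|T|$ edges join active vertices of equal sign, since the signs can be extended to $T$. The logarithm of the weight of the configuration is therefore at most
\[
3(C+1)n-\beta\mono(I)+3\beta|T|-Jk/2.
\]
By \eqref{eq:parameters}, we have $3\beta|T|\leq Jk/2$. There are at most $e^{2Cn}$ configurations, so
\[
\ln\Sigma\leq-\beta\mono(I)+5(C+1)n.
\]

Combining both bounds with \eqref{eq:factor} and \eqref{eq:parameters},
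\[
\big|\ln\bar Z_G-|\N|\ln\bar Z_\Gamma+\beta\mono(I)\big|\leq6(C+1)n+\beta n/d\leq\gamma\beta n/2.
\]
The graph $\Gamma$ and the number $\bar Z_\Gamma$ do not depend on $I$. Put $c:=\gamma\beta/(4(2+|\Gamma|))$. An approximation of $Z_G(B')$ within a factor $e^{c|G|}$ determines $\mono(I)$ within $3\gamma n/4$. This leaves room for rounding the logarithms, and so $B'$ is hard. \qed

\section{Remaining Proofs of Technical Lemmas}\label{sec:remaining}

\subsection{Proof of Lemma~\ref{lem:encode}}

Take the test and the gap $\eta$ from Theorem~\ref{thm:bclv}. Add one letter on which $p$ does not depend, and let $k$ denote the new number of letters. This preserves both cases of the theorem. If $M$ halts, there are now \emph{transitive} tuples $\pi$ of value $1$ on arbitrarily large sets. Indeed, take many disjoint copies of a tuple of value $1$, and let the new letter act as one cycle through all the points.

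We encode points by the following tree on $4k+4$ vertices. Start with a path $c_0c_1\cdots c_{2k+1}$. Attach two leaves to $c_{2k+1}$. For $1\leq j\leq2k$, attach to $c_j$ a pendant vertex, called \emph{port} $j$.

Let $G\in\G_\Delta$. A \emph{link} is an edge of $G$ whose endpoints both have degree $2$. Delete all links. A \emph{tile} is a remaining component that is isomorphic to our tree, in such a way that the ports have degree $2$ in $G$ and all other vertices have the same degree in $G$ as in the tree.

Tiles are vertex-disjoint, and each port meets exactly one link. The numbering of the ports of a tile is unique, because $c_1$ is its only vertex with exactly one neighbor of degree $1$ in $G$.

Let $X$ be the set of tiles. Put $\pi_i(x)=x'$ if port $2i-1$ of $x$ is adjacent to port $2i$ of $x'$. Each $\pi_i$ is a partial injection of $X$. Call $x$ \emph{complete} if $w(\pi)x$ is defined for every word $w$ of length at most $r$. Define
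\[
\Psi_0(G):=(4k+4)\sum_{x\text{ complete}}p\big(\{w:w(\pi)x=x\}\big).
\]
Charge the term of $x$ to its vertex $c_1$. The charge to any vertex is computable from the ball of radius $(r+2)(4k+4)$ around it. So $\Psi_0$ is a local parameter.

Suppose that $M$ does not halt. Extend each $\pi_i$ to a permutation of $X$ in any way. This does not change the term of a complete tile. Since $p\geq0$, Theorem~\ref{thm:bclv} gives
\[
\Psi_0(G)\leq(4k+4)(1-\eta)|X|\leq(1-\eta)|G|.
\]
The same bound is trivial if $X$ is empty.

Suppose that $M$ halts, and let $\pi$ be a transitive tuple of value $1$. Take one copy of the tree for each point $x$, and join port $2i-1$ of $x$ to port $2i$ of $\pi_i(x)$. The resulting graph $G$ is simple and connected, lies in $\G_3$, and has leaves. It is bipartite, because the odd and even ports lie on opposite sides of the tree. So $G$ is admissible.

Every edge of the tree has an endpoint of degree $3$, so the links of $G$ are exactly the added edges. Hence the tiles are the copies of the tree, and all of them are complete. This gives $\Psi_0(G)=|G|$.

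The parameter $\Psi(G):=(2/\eta)\big(\Psi_0(G)-(1-\eta/2)|G|\big)$ has the required properties. \qed

\subsection{Proof of Lemma~\ref{lem:zeroone}}

Let $b$ be the largest entry of $B$, and let $K\geq1$ be the ratio of its largest entry to its smallest. Put $\alpha:=(\xi/K)^{2\Delta^2}$. Form a random simple graph $H$ on $\Omega\times[N]$ by joining distinct vertices $(s,i)$ and $(t,j)$ independently with probability $B(s,t)/b$. Let $B'$ be $b$ times its adjacency matrix. Then $|\zeta_{st}(i,j)|\leq K$. Moreover $\zeta_{st}(i,j)$ has mean zero unless $(s,i)=(t,j)$, in which case it equals $-1$.

Consider the inequality
\begin{equation}\label{eq:cut}
\Big|N^{-2}\sum_{i,j}\zeta_{st}(i,j)f(i)f'(j)\Big|\leq\alpha.
\end{equation}
For fixed $s,t$ and fixed $f,f'\in\{\pm1\}^N$, Hoeffding's inequality shows that it fails with probability $e^{-\Omega(N^2)}$. There are only $4^N|\Omega|^2$ choices. So, with probability tending to $1$, it holds for all of them, and by convexity for all $f,f'\in[-1,1]^N$. Also with probability tending to $1$, any two vertices of $H$ have a common neighbor. An exhaustive search over $N$ and $H$ therefore finds a connected graph satisfying \eqref{eq:cut}.

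It remains to check that $B'$ is a refinement. Let $F$ be the edge set of a graph in $\G_\Delta$. A greedy choice gives an induced matching in $F$ with $k\geq|F|/(2\Delta^2)$ edges. In the definition of $\zeta_\sigma(F)$, condition on the indices of all vertices outside this matching. The expectation then factors over the edges of the matching. Each factor has the form \eqref{eq:cut}, once we divide by $K$ for every other edge incident to it. Hence
\[
|\zeta_\sigma(F)|\leq\alpha^kK^{|F|}\leq\xi^{|F|},
\]
as required. \qed

\end{document}
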